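\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\KK}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cV}{{\mathcal V}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Hyperbolicity and Arakelov inequalities in positive characteristic}
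\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study families of varieties of general type in characteristic $p$ that have tame degenerations and lift modulo $p^2$. When $p$ exceeds an explicit constant depending only on the generic fibre, we prove for such families the Viehweg--Zuo hyperbolicity theorem and an Arakelov inequality for pluricanonical direct images. As applications we obtain a Shafarevich type finiteness theorem over global function fields and an isotriviality theorem for families over abelian varieties.
\end{abstract}

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $f:X\to S$ be a surjective morphism with connected fibres from a smooth projective $k$-variety of dimension $n+1\ge 2$ to a smooth projective curve of genus $g$. Let $B$ be a reduced divisor on $S$ such that $f$ is smooth over $S-B$. Until the end of the introduction $f$ is assumed to be \emph{tame}, i.e., $D=(f^*B)_{\rm red}$ has simple normal crossings and the multiplicities of $f^*B$ are prime to $p$. Semistable families are tame. We put
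$$\omega_f=\omega_X(D)\otimes f^*\omega_S(B)^{-1}.$$

Shafarevich's conjecture predicts that a non-isotrivial family of varieties of general type can exist only if $2g-2+\deg B>0$, and that families with fixed base and fixed numerical type of the fibre are bounded. We prove both assertions, in every fibre dimension, for tame families that lift to $W_2(k)$, provided that $p$ is large in comparison with the fibre.

Let us say that a smooth projective variety $Y$ \emph{has level $l\ge 1$} if $lK_Y$ is linearly equivalent to the sum of a very ample divisor and an effective divisor. By Kodaira's lemma, $Y$ is of general type if and only if it has some level. For $m\ge 0$ we set
$$c(n,l,m)=(n+1)^2(l+1)(l+m+2).$$

\begin{Theorem}\label{hyperbolicity}
Assume that $f:(X,D)\to (S,B)$ lifts to $W_2(k)$, that its geometric generic fibre has level $l$ and that $p>c(n,l,0)$. If $2g-2+\deg B\le 0$ then $f$ is birationally isotrivial.
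\end{Theorem}

So if such a family is not birationally isotrivial then it has at least three singular fibres over $\PP^1$, and at least one over an elliptic curve.

\begin{Theorem}\label{Arakelov}
Assume that $f:(X,D)\to (S,B)$ lifts to $W_2(k)$ and that its geometric generic fibre has level $l$. If $m\ge 1$ and $p>c=c(n,l,m)$ then
$$\mu_{\max}(f_*\omega_f^m)\le L_{\max}(f_*\omega_f^m)\le \frac{p+1}{p-c}\cdot\frac{mn}{2}\cdot\max(0,\,2g-2+\deg B).$$
\end{Theorem}

Here $L_{\max}$ is the limit of the normalized maximal slopes of Frobenius pullbacks. The bound on $p$ does not involve $g$, $B$, the singular fibres or the height of the family, and $f$ need not lift to characteristic zero. Hence these theorems cannot be obtained by reducing complex results modulo almost all primes. Note also that $\omega_f$ is not required to be nef on any fibre.

\begin{Corollary}\label{finiteness}
For all positive integers $n,l,d$ there exists an explicit $p_0$ with the following property. Let $(S,B)$ be defined over a finite field $k_0$ of characteristic $p>p_0$. Consider the semistable families of relative dimension $n$ over $(S,B)$ that are defined over $k_0$, lift to $W_2(\bar k_0)$, and whose geometric generic fibre $Y$ carries a very ample divisor $H$ such that $|lK_Y-H|\ne\emptyset$ and $K_YH^{n-1}\le d$. Then their generic fibres fall into finitely many birational classes over $k_0(S)$.
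\end{Corollary}

Theorems \ref{hyperbolicity} and \ref{Arakelov} are deduced from Theorem \ref{general}, in which the base has arbitrary dimension and the family is restricted to a curve that need not lift. In particular, we get isotriviality of liftable smooth families over abelian varieties (see Corollary \ref{nef-base}).

\medskip

In characteristic zero the conjecture is due to Parshin \cite{Par} and Arakelov \cite{Ar} in the case of curves. For fibres of higher dimension hyperbolicity and boundedness were established by Migliorini \cite{Mi}, Kov\'acs \cite{Ko}, Bedulev--Viehweg \cite{BV}, Viehweg--Zuo \cite{VZ1} and Kov\'acs--Lieblich \cite{KL}. The complex version of Theorem \ref{hyperbolicity} is in \cite{VZ1}. That of Theorem \ref{Arakelov}, without the factor $\frac{p+1}{p-c}$, is in \cite{VZ2} and \cite{MVZ}.

In positive characteristic, semistable families of curves were treated by Szpiro \cite{Sz} (see \cite{SX} for recent Arakelov inequalities in this case). For families that lift to $W_2(k)$, the results of \cite{Il}, \cite{OV}, \cite{LSZ} and \cite{La2} control the slopes of Hodge bundles; applications to abelian schemes can be found in \cite{Ch}. This corresponds to $m=1$, and Hodge bundles do not in general detect variation of the fibres. Patakfalvi \cite{Pat} and Ejiri \cite{Ej} proved lower bounds for slopes of pluricanonical direct images. We are not aware of earlier upper bounds as in Theorem \ref{Arakelov} for $m,n\ge 2$.

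If $\omega_f$ is ample on all the fibres, one can try to repeat the argument of \cite{Ko} with the help of \cite{DI}. In general the complex proofs resolve the singularities of pluricanonical divisors on $X$. Even if such a resolution exists in characteristic $p$, there is no reason why it should lift to $W_2(k)$. We use instead the obstruction $\delta\in H^1(Y,F^*T_Y)$ to lifting the Frobenius morphism of the fibre $Y$. This is an arithmetic analogue of the Kodaira--Spencer class, as in the work of Raynaud \cite{Ra}, Buium \cite{Bu} and Dupuy \cite{Du}. The $n$-th power of a geometric Kodaira--Spencer class often vanishes, but we show that $\delta^n\in H^n(Y,\omega_Y^{-p})$ is non-zero and that it remains so after multiplication by a high power of a pluricanonical form. As $\delta$ depends linearly on a lifting of the Frobenius morphism of $S$, this bounds the slopes of such forms.

We do not know whether the theorems hold for smaller $p$, and the method does not cover wild degenerations or fibres that are not of general type.

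\medskip

Section 1 collects facts on slopes, a vanishing lemma and a base change construction. In Section 2 we find pluricanonical forms of non-negative slope. Section 3 concerns the class $\delta$ and its top power. The results stated above are proved in Section 4.

\subsection*{Notation}

The letter $F$ denotes the absolute Frobenius morphism. A bundle of the form $F^*\cG$ is always endowed with its canonical connection. For Cartier's isomorphism and Cartier's descent we refer to \cite[Theorems 7.2 and 5.1]{Ka}. If $Y$ is smooth over a perfect field then $\Tr^e:F^e_*\omega_Y\to\omega_Y$ is the trace map, and we use the same symbol for its twists by line bundles.

A family over a curve is \emph{birationally isotrivial} if all but finitely many of its closed fibres are birational to each other over $k$. The maximal slope of the zero sheaf is $-\infty$.

\section{Preliminaries}

\subsection{Slopes of vectors}

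Let $C$ be a smooth projective curve over $k$ and let $\KK$ be an algebraic closure of $k(C)$. Let $\cE$ be a vector bundle on $C$. By \cite[Theorem 2.7]{La1}, for $e\gg 0$ all the Harder--Narasimhan factors of $F^{e*}\cE$ are strongly semistable. We divide their slopes by $p^e$, and we denote the largest and the smallest of the resulting numbers by $L_{\max}(\cE)$ and $L_{\min}(\cE)$.

For $0\ne w\in \cE\otimes\KK$ we define the \emph{slope} $\lambda(w)$ as the largest $\lambda$ such that $F^{e*}w$ lies in the step of the filtration formed by the factors of slope $\ge p^e\lambda$. We set $\lambda(0)=\infty$. Tensor products and finite pullbacks of strongly semistable bundles are strongly semistable (see \cite{RR} and \cite{La1}). Since $\KK$ is perfect, we get the following properties.
\begin{enumerate}
\item[(S1)] The sets $\{w:\lambda(w)\ge t\}$ are $\KK$-subspaces. The extreme values of $\lambda$ on non-zero vectors are $L_{\min}(\cE)$ and $L_{\max}(\cE)$.
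\item[(S2)] Maps of vector bundles do not decrease $\lambda$. Moreover, we have $\lambda(w\otimes w')=\lambda(w)+\lambda(w')$ and $\lambda(F^*w)=p\lambda(w)$.
\item[(S3)] A finite pullback multiplies $L_{\min}$ and $L_{\max}$ by its degree.
\end{enumerate}

We need two more facts. The difference $L_{\max}(\cE)-\mu_{\max}(\cE)$ is bounded in terms of $C$ and the rank of $\cE$ (see \cite[Corollary 2.5]{La1}). Strongly semistable bundles of degree zero form a neutral Tannakian category, with a fibre functor attached to each point of $C(k)$ (see \cite{BPS}).

\subsection{A vanishing lemma}\label{fibre}

In this subsection $Y$ is a smooth projective variety of dimension $n\ge 1$ over an algebraically closed field $\KK$ of characteristic $p>n^2$. We assume that $Y$ lifts to $W_2(\KK)$ and that it has level $l$. We write $K=K_Y$ and $R_m=H^0(Y,mK)$. Let us fix a very ample divisor $H$ and a non-zero section $\eta\in H^0(Y,lK-H)$.

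\begin{Definition}
A pair of integers $(x,y)$ is \emph{good} if $x\ge n$ and $y>(n+1)(x+n)$. For a good pair we set
$$W_{x,y}=\eta^y\cdot H^0(Y,K+xK+yH)\subset R_{1+x+yl}.$$
\end{Definition}

Positive multiples of a good pair are good. The proof of part 2 below is the classical argument for Griffiths' vanishing theorem.

\begin{Lemma}\label{vanishing}
Let $(x,y)$ be a good pair and let $A=xK+yH$. Then
\begin{enumerate}
\item $A$ and $K+A$ are very ample, so $W_{x,y}$ maps $Y$ birationally onto its image,
\item $H^b(Y,\Omega_Y^a(-A))=0$ for $a\ge 1$ and $b<n$,
\item $\Tr^e:H^0(Y,K+p^eA)\to H^0(Y,K+A)$ is surjective for all $e\ge 0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \cite[Corollaire 2.8]{DI}, Kodaira's vanishing holds on smooth projective varieties of dimension $\le p$ that lift to $W_2(\KK)$. So $G=K+(n+1)H$ is $0$-regular and hence globally generated. Each of $A$ and $K+A$ is the sum of a positive multiple of $G$ and a positive multiple of $H$. This gives 1.

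By Serre's duality, 2 says that $H^j(Y,\Omega_Y^i(A))=0$ for $j>0$ and $0\le i<n$. The bundle $\cG=\Omega_Y(2H)$ is globally generated, with determinant $K+2nH$. The divisor
$$M=A-K-2iH-i(K+2nH)=(x-i-1)G+\bigl(y-(n+1)(x+i-1)\bigr)H$$
is ample. Let $\pi:P\to Y$ be the fibre product of $i$ copies of $\PP(\cG)\simeq\PP(\Omega_Y)$. Then $P$ lifts to $W_2(\KK)$ and $\dim P\le n^2$. The line bundle $L=\cO_P(n+1,\dots,n+1)\otimes\pi^*\cO_Y(M)$ is ample, and
$$R\pi_*(\omega_P\otimes L)=\Omega_Y^{\otimes i}(A).$$
So this sheaf has no higher cohomology. Since $i<p$, it contains $\Omega_Y^i(A)$ as a direct summand.

As multiples of good pairs are good, it suffices to prove 3 for $e=1$. The dual of the trace is the composition
$$H^n(Y,\cO_Y(-A))\to \HH^n(Y,\Omega_Y^\bullet(-pA))\to H^n(Y,\cO_Y(-pA)).$$
The first map is an edge map of the conjugate spectral sequence. It is injective because $H^{n-1-a}(Y,\Omega^a_Y(-A))=0$ for $a\ge 1$. The second map is injective because $H^{n-a}(Y,\Omega_Y^a(-pA))=0$ for $a\ge 1$.
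\end{proof}

\subsection{Tame families and their models}

From now on the base $S$ can have any dimension. Let $X$ and $S$ be smooth projective $k$-varieties and let $f:X\to S$ be a flat morphism with connected fibres of dimension $n\ge 1$. Let $B\subset S$ and $D=(f^*B)_{\rm red}$ be simple normal crossing divisors.

\begin{Definition}
We call $f:(X,D)\to(S,B)$ a \emph{tame family} if
$$df:T_X(-\log D)\to f^*T_S(-\log B)$$
is surjective and either $f^*B=D$, or $S$ is a curve and the multiplicities of $f^*B$ are prime to $p$. A \emph{lifting} of $f$ to $W_2(k)$ is a morphism $\tilde f:(\tilde X,\tilde D)\to(\tilde S,\tilde B)$ of smooth $W_2(k)$-schemes with relative simple normal crossing divisors that reduces to $f$, and such that each component of $\tilde B$ pulls back to an integral combination of components of $\tilde D$.
\end{Definition}

If $S$ is a curve, this agrees with the definition from the introduction. We write $T_f=\ker df$ and $\omega_f=(\det T_f)^{-1}$.

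Let $\rho:C\to S$ be a morphism from a smooth projective curve, with image not contained in $B$. A \emph{model of $f$ over $C$} is a flat projective Gorenstein morphism $f':X'\to C$, together with a morphism $\tau:X'\to X$ over $\rho$, satisfying two conditions. The map $X'\to X\times_SC$ is an isomorphism over $\rho^{-1}(S-B)$, and the resulting identification of $\tau^*\omega_f$ with $\omega_{X'/C}$ extends to an isomorphism on $X'$. A finite base change of a model is again a model.

\begin{Lemma}\label{models}
If $f^*B=D$ then $X\times_SC$ is a model for every $\rho$. If $S$ is a curve then a model exists for some finite $\rho$.
\end{Lemma}

\begin{proof}
If $f^*B=D$ then $\omega_f=\omega_{X/S}$, and this sheaf commutes with base change.

Now let $S$ be a curve and let $f^*B=\sum m_iD_i\ne 0$. Let $N$ be the least common multiple of the $m_i$. We obtain $C$ by adjoining the $N$-th root of a rational function with a simple zero at each point of $B$, and we let $X'$ be the normalization of $X\times_SC$. The eigensheaves of $\mu_N$ in $\tau_*\cO_{X'}$ are reflexive of rank one, hence invertible. So $X'$ is Cohen--Macaulay. The ramification index of $\tau$ over $D_i$ is $N/m_i$. Therefore $B'=(\rho^*B)_{\rm red}$ and $D'=(\tau^*D)_{\rm red}$ satisfy $f'^*B'=D'$. Over a neighbourhood of $B$, Hurwitz's formula for tame covers gives
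$$K_{X'}+D'=\tau^*(K_X+D)\quad\hbox{and}\quad K_C+B'=\rho^*(K_S+B).$$
So $\omega_{X'/C}=\tau^*\omega_f$. In particular, $f'$ is Gorenstein.
\end{proof}

\section{Slopes of pluricanonical forms}\label{slopes}

Let $f$ be a tame family that lifts to $W_2(k)$ and let $f':X'\to C$ be a model of $f$. Let $Y$ be the fibre of $f'$ over $\KK=\overline{k(C)}$. We assume that $Y$ has level $l$ and $p>n^2$. Since $\tilde S$ is smooth, the given $\KK$-point of $S-B$ lifts to a $W_2(\KK)$-point of $\tilde S$. So $Y$ lifts to $W_2(\KK)$ and we can use the notation of Subsection \ref{fibre}.

Let us write $\omega=\omega_{X'/C}$ and $\cE_m=f'_*\omega^m$. Then $R_m=\cE_m\otimes\KK$, so each pluricanonical form on $Y$ has a slope. By (S2) we have $\lambda(ww')\ge\lambda(w)+\lambda(w')$.

\begin{Lemma}\label{trace}
Let $q=p^e$ and $\nu\ge 1$. The map $\Tr^e:R_{1+q(\nu-1)}\to R_\nu$ satisfies $q\lambda(\Tr^ew)\ge\lambda(w)$.
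\end{Lemma}

\begin{proof}
Let $X'_e$ be the base change of $X'$ by $F^e:C\to C$ and let $\Phi:X'\to X'_e$ be the relative Frobenius morphism. Duality for finite morphisms gives a map $\Phi_*\omega\to\omega_{X'_e/C}$. Let us tensor it with $\omega_{X'_e/C}^{\nu-1}$ and push it forward to $C$. By flat base change we get a map $\cE_{1+q(\nu-1)}\to F^{e*}\cE_\nu$. Over $\KK$ it sends $w$ to $F^{e*}(\Tr^ew)$, so the lemma follows from (S2).
\end{proof}

The next proposition combines Viehweg's self-improving argument from \cite{Vi} with Frobenius traces, as was done in \cite{Pat} and \cite{Ej}. We apply it only to the subspace $W_{x,y}$, so the canonical ring of $Y$ need not be finitely generated.

\begin{Proposition}\label{positivity}
Let $(x,y)$ be a good pair and let $\lambda_W$ be the minimum of $\lambda$ on $W=W_{x,y}$. Then $\lambda_W\ge 0$. If $\lambda_W=0$ then $L_{\max}(\cE_N)\le 0$ for all $N\ge 1$.
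\end{Proposition}

\begin{proof}
Let $N\ge 0$ and $0\ne s\in R_N$. It is enough to find $\varepsilon'>0$ such that $\lambda_W\ge\varepsilon'\lambda(s)$. Indeed, the first assertion is then the case $s=1\in R_0$, and the second one follows from (S1). Let us set $A=xK+yH$ and $\nu=1+x+yl$.

\medskip

\emph{Step 1.} Let us choose $q_0=p^{e_0}>1$ larger than the multiplicity of $s$ at every point of $Y$. Then $s\notin{\mathfrak m}^{[q_0]}$ for the maximal ideal $\mathfrak m$ of every closed point. So the map
$$F^{e_0}_*\cO_Y(K-NK)\to\cO_Y(K),\qquad v\mapsto\Tr^{e_0}(sv)$$
is surjective. Let $\cB$ be its kernel. By Fujita's vanishing theorem \cite{Fu} there exists a power $q_1>N$ of $p$ such that $H^1(Y,\cB(q_1A+M))=0$ for all nef divisors $M$. We can also assume that $(q_0-1)q_1A-NK$ is ample. For $i\ge 0$ let us put
$$b_i=\frac{q_0^i-1}{q_0-1},\qquad L_i=q_1q_0^iA-b_iNK=q_1A+b_i\bigl((q_0-1)q_1A-NK\bigr).$$
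Then $L_{i+1}=q_0L_i-NK$ and $H^1(Y,\cB(L_i))=0$. So the above map induces surjections $H^0(Y,K+L_{i+1})\to H^0(Y,K+L_i)$.

Let us write $q=p^e=q_1q_0^i$ and $b=b_i$. Composing these surjections with the one from part 3 of Lemma \ref{vanishing}, we see that every $u\in H^0(Y,K+A)$ equals $\Tr^e(s^bv)$ for some $v\in H^0(Y,K+L_i)$. Hence every $w=\eta^yu\in W$ can be written as
\begin{equation}\label{as-trace}
w=\Tr^e(s^b\cdot\eta^{qy}v),\qquad \eta^{qy}v\in R_{1+q(\nu-1)-bN}.
\end{equation}
When $i\to\infty$, the ratio $b/q$ tends to $\varepsilon=1/(q_1(q_0-1))$, and $\varepsilon N<1$.

\medskip

\emph{Step 2.} Let us write $1+q(\nu-1)-bN=a\nu+r$ with $0\le r<\nu$. Then $a\le q$ and $a/q$ tends to $(\nu-1-\varepsilon N)/\nu>0$. We have
$$\eta^{qy}v\in\eta^{ay}\cdot H^0(Y,a(K+A)+rK).$$
Since $K+A$ is very ample, $\bigoplus_{a\ge 0}H^0(Y,a(K+A)+rK)$ is a finitely generated module over $\Sym^\bullet H^0(Y,K+A)$. So there is $a_0$, independent of $i$ and $r$, such that for large $i$ the section $\eta^{qy}v$ is a sum of products of $a-a_0$ elements of $W$ and one element of $R_{a_0\nu+r}$.

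Let us take $w$ with $\lambda(w)=\lambda_W$. Then (\ref{as-trace}) and Lemma \ref{trace} give
$$q\lambda_W\ge b\lambda(s)+(a-a_0)\lambda_W-{\rm const},$$
where the constant does not depend on $i$. Dividing by $q$ and passing to the limit, we get $(1+\varepsilon N)\lambda_W\ge\nu\varepsilon\lambda(s)$.
\end{proof}

\section{Liftings of the Frobenius morphism}

We keep the assumptions of Section \ref{slopes} and we fix a lifting $\tilde f$ of $f$. Our goal is to construct a sufficiently non-degenerate pairing between $\cE_{p+1}$ and a bundle that comes from the base.

\subsection{The bundle of Frobenius liftings}

A local \emph{Frobenius lifting} of $(\tilde S,\tilde B)$ is a local lifting $\psi$ of $F$, semilinear with respect to the Frobenius automorphism of $W_2(k)$, such that $\psi^*t=t^p(1+pu)$ for local equations $t$ of the components of $\tilde B$. Such liftings form a torsor under $F^*T_S(-\log B)$. Each of them defines a local section $\zeta_\psi=d\psi/p$ of $F^*T_S(-\log B)\otimes\Omega_S(\log B)$. For a local function $z$ and a local section $h$ of $F^*T_S(-\log B)$ we have
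\begin{equation}\label{zeta}
\zeta_\psi(F^*dz)=z^{p-1}dz+(\hbox{an exact form}),\qquad \zeta_{\psi+h}=\zeta_\psi+\nabla h
\end{equation}
(see \cite[\S 2 and 4.2]{DI} and \cite[\S\S 9--10]{EV}). The torsor is the preimage of $1$ in an extension
\begin{equation}\label{V}
0\to F^*T_S(-\log B)\to\cV\to\cO_S\to 0.
\end{equation}

The connection used in the next proof identifies $\cV$, up to sign, with the inverse Cartier transform \cite{OV} of the Higgs bundle $\cO_S\oplus T_S(-\log B)$.

\begin{Lemma}\label{slope-V}
Let $S$ be a curve and let $\kappa=2g-2+\deg B$. If $\kappa\le 0$ then $L_{\min}(\cV)=0$. If $\kappa>0$ then $L_{\min}(\cV)\ge-(p+1)\kappa/2$.
\end{Lemma}

\begin{proof}
The first assertion is clear from (\ref{V}), so let $\kappa>0$. The bundle $\cV$ has rank $2$ and slope $-p\kappa/2$. By (\ref{zeta}), the rule $\nabla\psi=\zeta_\psi$ extends the canonical connection on $F^*T_S(-\log B)$ to a logarithmic connection on $\cV$.

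The only line subbundle preserved by $\nabla$ is $F^*T_S(-\log B)$. Indeed, any other one would give a Frobenius lifting at the generic point with $\zeta_\psi=0$. This is impossible, as $z^{p-1}dz$ is not exact for a local coordinate $z$.

Assume that $\cV$ has a destabilizing line subbundle $M$, with quotient $Q$. Then $M\ne F^*T_S(-\log B)$, so $\nabla$ induces a non-zero map $M\to Q\otimes\Omega_S(\log B)$. Hence $\deg M-\deg Q\le\kappa$ and $L_{\min}(\cV)=\deg Q\ge-(p+1)\kappa/2$.

If $\cV$ is semistable but not strongly semistable, let $e\ge 1$ be minimal such that $F^{e*}\cV$ is unstable. By Cartier's descent its destabilizing subbundle is not preserved by the canonical connection. The same argument gives $L_{\min}(\cV)\ge-p\kappa/2-\kappa/(2p^e)$. Finally, if $\cV$ is strongly semistable then $L_{\min}(\cV)=-p\kappa/2$.
\end{proof}

\subsection{The top power of the obstruction class}

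Let $\cV_X$ be the extension (\ref{V}) for $(\tilde X,\tilde D)$. Local logarithmic liftings of $F\circ f=f\circ F$ to morphisms from $\tilde X$ to $\tilde S$ form a torsor under $F^*f^*T_S(-\log B)$. The map $\psi\mapsto\psi\circ\tilde f$ identifies it with the pullback of the torsor defining $\cV$. If $\varphi$ is a local Frobenius lifting of $(\tilde X,\tilde D)$ then $\tilde f\circ\varphi$ is a section of the same torsor, and the map $\varphi\mapsto\tilde f\circ\varphi$ is equivariant with respect to $F^*df$. Since $df$ is surjective, we obtain an exact sequence of vector bundles
$$0\to F^*T_f\to\cV_X\to f^*\cV\to 0,$$
in which the preimage of $\psi$ consists of all $\varphi$ such that $\tilde f\circ\varphi=\psi\circ\tilde f$.

After pulling back to $X'$, the connecting homomorphism gives a map
$$\delta:\rho^*\cV\to R^1f'_*(\tau^*F^*T_f).$$
Cup product and exterior product then give a map $(\rho^*\cV)^{\otimes n}\to R^nf'_*\omega^{-p}$. Using the trace $R^nf'_*\omega\to\cO_C$, we get a map of vector bundles
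$$\Theta:(\rho^*\cV)^{\otimes n}\otimes\cE_{p+1}\to\cO_C.$$

Let us fix a Frobenius lifting $\psi$ on an open subset $U\subset S-B$ that meets $\rho(C)$, and let us view it as a vector in $\rho^*\cV\otimes\KK$. For $w\in R_{p+1}$ we have
$$\Theta(\psi^{\otimes n}\otimes w)=\langle\delta(\psi)^n,w\rangle,$$
where $\delta(\psi)^n\in H^n(Y,\omega_Y^{-p})$ and the bracket is Serre's pairing.

\begin{Lemma}\label{generic}
The class $\delta(\psi)^n$ is the image of a class $\xi\in\HH^n(Y,\Omega_Y^\bullet\otimes\omega_Y^{-p})$ whose restriction to the generic point of $Y$ is non-zero.
\end{Lemma}

\begin{proof}
Let us cover $f^{-1}(U)$ by open sets $U_\alpha$ with Frobenius liftings $\varphi_\alpha$ lying over $\psi$. The differences $h_{\alpha\beta}=\varphi_\beta-\varphi_\alpha$ are sections of $F^*T_f$, and their restrictions to $Y$ represent $\delta(\psi)$. The map $\zeta_{\varphi_\alpha}$ sends $F^*f^*\Omega_S$ into $f^*\Omega_S$, so it induces a section $\zeta_\alpha$ of $F^*T_f\otimes\Omega_{X/S}$ over $U_\alpha$.

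By (\ref{zeta}) we have $\nabla\zeta_\alpha=0$ and $\zeta_\beta-\zeta_\alpha=\nabla h_{\alpha\beta}$ in the relative de Rham complex. This complex is $\cO_S$-linear. So after restricting to $Y$ we get a class $\gamma\in\HH^1(Y,\Omega_Y^\bullet\otimes F^*T_Y)$ that maps to $\delta(\psi)$. Let $\xi$ be the image of $\gamma^n$ under the horizontal map $(F^*T_Y)^{\otimes n}\to\omega_Y^{-p}$.

Let $z_1,\dots,z_n$ be local functions on $X$ that restrict to \'etale coordinates at the generic point of $Y$. At this point $\gamma$ is the class of $\zeta_\alpha$. So, with respect to the horizontal generator $F^*(\partial_{z_1}\wedge\dots\wedge\partial_{z_n})$ of $\omega_Y^{-p}$, the class $\xi$ is represented by
$$\pm\, n!\;\zeta_\alpha(F^*dz_1)\wedge\dots\wedge\zeta_\alpha(F^*dz_n).$$
By (\ref{zeta}) this form is cohomologous to $\pm\, n!\,(z_1\cdots z_n)^{p-1}dz_1\wedge\dots\wedge dz_n$. Since $n<p$, it is not exact by Cartier's isomorphism.
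\end{proof}

\subsection{Non-vanishing}

For $n=1$ the following argument is essentially Raynaud's proof that the Frobenius morphism of a curve of genus at least $2$ does not lift (see \cite{Ra}).

\begin{Proposition}\label{non-vanishing}
Let $m\ge 0$ and $0\ne s\in R_m$. Assume that $p=jm+x+yl$, where
$$j\ge 0,\qquad x\ge n(m+l+1),\qquad y>(n+1)(x+n).$$
Then there exists $w\in W_{x,y}$ such that $\Theta(\psi^{\otimes n}\otimes s^jw)\ne 0$.
\end{Proposition}

\begin{proof}
Let $\Gamma$ and $E$ be the divisors of $s$ and $\eta$. The sheaves
$$\cC^a=\Omega_Y^a\otimes\omega_Y^{-p}\bigl((j+a)\Gamma+(y+a)E\bigr),\qquad 0\le a\le n,$$
form a complex under the canonical connection. It contains $\Omega_Y^\bullet\otimes\omega_Y^{-p}$ and it has the same generic stalk. So by Lemma \ref{generic} the image of $\xi$ in $\HH^n(Y,\cC^\bullet)$ is non-zero.

Since $\Gamma\sim mK$ and $E\sim lK-H$, we have
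$$\cC^a\simeq\Omega_Y^a\bigl(-(x-a(m+l))K-(y+a)H\bigr).$$
All the pairs $(x-a(m+l),y+a)$ are good. So Lemma \ref{vanishing} gives $H^{n-a}(Y,\cC^a)=0$ for $a\ge 1$, and the map $\HH^n(Y,\cC^\bullet)\to H^n(Y,\cC^0)$ is injective. Therefore
$$s^j\eta^y\cdot\delta(\psi)^n\ne 0\quad\hbox{in}\quad H^n(Y,-xK-yH).$$
By Serre's duality this class pairs non-trivially with some $u\in H^0(Y,K+xK+yH)$. We take $w=\eta^yu$.
\end{proof}

\section{Hyperbolicity and boundedness}

\subsection{The general inequality}

\begin{Theorem}\label{general}
Let $f:(X,D)\to(S,B)$ be a tame family of relative dimension $n$ with a lifting to $W_2(k)$. Let $f':X'\to C$ be a model of $f$ over $\rho:C\to S$, whose geometric generic fibre has level $l$. Let us set $\beta=-L_{\min}(\rho^*\cV)\ge 0$.
\begin{enumerate}
\item If $m\ge 1$ and $p>c=c(n,l,m)$ then
$$L_{\max}(f'_*\omega_{X'/C}^m)\le\frac{mn\beta}{p-c}.$$
\item If $p>c(n,l,0)$ and $\beta=0$ then $f'$ is birationally isotrivial.
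\end{enumerate}
\end{Theorem}

\begin{proof}
In both cases $p>n^2$. Every non-zero vector of $\cO_C\otimes\KK$ has slope zero. So if $s$, $j$ and $w$ are as in Proposition \ref{non-vanishing}, then (S1) and (S2) applied to $\Theta$ give
\begin{equation}\label{key}
j\lambda(s)+\lambda(w)\le n\beta.
\end{equation}

To prove 1, let us set $y=(n+1)^2(m+l+2)$. Let $x$ be the integer such that
$$n(m+l+1)\le x<n(m+l+1)+m\quad\hbox{and}\quad x\equiv p-yl\pmod m.$$
Then $x+n<(n+1)(m+l+2)$. So $y>(n+1)(x+n)$ and $x+yl<(l+1)y=c$. Hence the integer $j=(p-x-yl)/m$ satisfies $j>(p-c)/m>0$, and Proposition \ref{non-vanishing} applies to every non-zero $s\in R_m$. By Proposition \ref{positivity} we have $\lambda(w)\ge 0$. So (\ref{key}) gives $\lambda(s)\le n\beta/j\le mn\beta/(p-c)$, which proves 1.

To prove 2, we take $m=j=0$ and $s=1$. Let $x$ be the integer such that $n(l+1)\le x<n(l+1)+l$ and $x\equiv p\pmod l$, and let $y=(p-x)/l$. Then $x+n<(n+1)(l+2)$. The assumption on $p$ gives $y>(n+1)^2(l+2)>(n+1)(x+n)$. By (\ref{key}) the space $W=W_{x,y}\subset R_{p+1}$ contains a vector of slope $\le 0$. So by Proposition \ref{positivity} all non-zero vectors of $W$ have slope zero, and $L_{\max}(\cE_N)\le 0$ for all $N\ge 1$.

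After a base change by a power of the $k$-linear Frobenius morphism, we can assume that the Harder--Narasimhan factors of $\cE_{p+1}$ are strongly semistable. This does not change the closed fibres. The maximal destabilizing subsheaf $\cG\subset\cE_{p+1}$ is then strongly semistable of degree zero and $W\subset\cG\otimes\KK$. Let $\cI_a$ be the image of $\Sym^a\cG\to\cE_{a(p+1)}$. As a quotient of $\cG^{\otimes a}$ it has $L_{\min}\ge 0$, and as a subsheaf of $\cE_{a(p+1)}$ it has $L_{\max}\le 0$. So $\cI_a$ is strongly semistable of degree zero and it belongs to the Tannakian category generated by $\cG$.

Isomorphisms between two fibre functors on this category form a torsor under an affine group scheme of finite type over $k$. As $k$ is algebraically closed, any two fibre functors are isomorphic. So the graded algebras $\bigoplus_a\cI_a\otimes k(t)$, $t\in C(k)$, are all isomorphic. In other words, all closed fibres of $Z=\Proj\bigoplus_a\cI_a\to C$ are isomorphic. By part 1 of Lemma \ref{vanishing}, the rational map from $X'$ to $Z$ is birational on the geometric generic fibre. Hence it is birational on all but finitely many closed fibres.
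\end{proof}

\subsection{Families over curves}

\begin{proof}[Proof of Theorems \ref{hyperbolicity} and \ref{Arakelov}]
By Lemma \ref{models} there is a model over some finite cover $\rho:C\to S$. By (S3) and Lemma \ref{slope-V} we have
$$\beta\le\deg\rho\cdot\frac{p+1}{2}\cdot\max(0,\,2g-2+\deg B).$$
So Theorem \ref{hyperbolicity} follows from part 2 of Theorem \ref{general}. The natural map $\rho^*f_*\omega_f^m\to\cE_m$ is generically an isomorphism, so $\deg\rho\cdot L_{\max}(f_*\omega_f^m)\le L_{\max}(\cE_m)$. Now Theorem \ref{Arakelov} follows from part 1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finiteness}]
Let us take the good pair $(x,y)=(n,\,2n(n+1)+1)$ and set
$$m=1+x+yl,\qquad a=(md)^n,\qquad p_0=c(n,l,ma).$$
Let $f$ be one of our families. It is its own model, and the bundles $\cE_N=f_*\omega_f^N$ are defined over $k_0$. By Theorem \ref{Arakelov} the numbers $\mu_{\max}(\cE_m)$ and $\mu_{\max}(\cE_{ma})$ are bounded from above independently of $f$.

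A divisor in $|NK_Y|$ has $H$-degree at most $Nd$, and hence multiplicity at most $Nd$ at any point. So
\begin{equation}\label{h0}
\dim R_N\le\binom{Nd+n}{n}.
\end{equation}
In particular, the rank of $\cE_m$ is bounded. Let $b$ be an upper bound for $L_{\max}-\mu_{\max}$ on non-zero bundles on $S$ of at most this rank. Let $\cG\subset\cE_m$ be the step of the Harder--Narasimhan filtration formed by the factors of slope $\ge-b$. Then $L_{\max}(\cE_m/\cG)<0$, so Proposition \ref{positivity} implies that $W_{x,y}\subset\cG\otimes\KK$. Therefore $\cG$ maps the generic fibre of $f$ birationally onto a geometrically integral subvariety $Z$ of $\PP(\cG\otimes k_0(S))$.

By (\ref{h0}) the degree of $Z$ is at most $a$. So $Z$ is set-theoretically cut out by forms of degree $a$ (use cones over linear projections). Thus $Z$ is determined by $\cG$ and by the quotient $\cI$ of $\Sym^a\cG$ given by its image in $\cE_{ma}$.

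The bundles $\cG$ have bounded rank and bounded slopes. The bundles $\cI$ have degree bounded from above. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, both are parametrized by $k_0$-points of finitely many Quot schemes of finite type. Since $k_0$ is finite, there are only finitely many possibilities for $Z$.
\end{proof}

\begin{Example}
Theorem \ref{Arakelov} and Corollary \ref{finiteness} fail for non-liftable families. Let $f$ be a smooth non-isotrivial family of curves of genus at least $3$ over a projective curve $S$ defined over a finite field with $q$ elements. Then $\deg f_*\omega_f^2>0$. Base change by the $q$-power Frobenius endomorphism of $S$ preserves $g$, $B=0$, $n=1$ and $l=3$, but it multiplies this degree by $q$.
\end{Example}

\begin{Remark}
A complex semistable family with fibres of general type can be spread out over a smooth $\mathbb Z$-scheme. Its general reductions lift to $W_2$ and their generic fibres have a fixed level. So letting $p\to\infty$ in Theorem \ref{Arakelov}, we recover the inequality of \cite{VZ2} and \cite{MVZ} for such families without using Hodge theory.
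\end{Remark}

\subsection{Bases of higher dimension}

In Theorem \ref{general} the morphism $\rho$ is not assumed to lift. This gives the following result on all curves that meet $S-B$.

\begin{Corollary}\label{nef-base}
Let $f:(X,D)\to(S,B)$ be a tame family with $f^*B=D$ that lifts to $W_2(k)$. Let $\rho:C\to S$ be a morphism from a smooth projective curve, with image not contained in $B$. Assume that the geometric generic fibre of $f':X'=X\times_SC\to C$ has level $l$.
\begin{enumerate}
\item If $m\ge 1$ and $p>c=c(n,l,m)$ then
$$L_{\max}(f'_*\omega_{X'/C}^m)\le\frac{pmn}{p-c}\cdot\max\bigl(0,\,L_{\max}(\rho^*\Omega_S(\log B))\bigr).$$
\item If $p>c(n,l,0)$ and $\rho^*T_S(-\log B)$ is nef then $f'$ is birationally isotrivial.
\end{enumerate}
The nefness assumption holds for all $\rho$ if $S$ is an abelian variety and $B=0$, or if $S$ is a toric variety and $B$ is its toric boundary.
\end{Corollary}

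\begin{proof}
By Lemma \ref{models}, $f'$ is a model. The sequence (\ref{V}) shows that
$$\beta\le p\cdot\max\bigl(0,\,L_{\max}(\rho^*\Omega_S(\log B))\bigr).$$
So both assertions follow from Theorem \ref{general}. In the two examples $T_S(-\log B)$ is trivial.
\end{proof}

\end{document}
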